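# Finite-time blow-up for supercritical Bose gases with soft interactions, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite-time blow-up for the bosonic Boltzmann–Nordheim equation has been known only for solutions that are spatially homogeneous and radial in velocity. We remove both restrictions for Maxwellian and soft kernels. We also treat the Landau–Bose–Einstein equation, including the Coulomb case. Below the critical temperature, no function-valued solution obeying the conservation laws and the H-theorem survives beyond a time determined by its mass and energy. The temperature threshold is sharp. The proof rests on a new inequality that bounds supercritical mass by entropy production. For hard spheres we prove less: a global supercritical solution must grow faster than $t^3$ in $L^\infty$.

## 1. Introduction

### 1.1 The problem

We consider
$$\partial_t f+v\cdot\nabla_x f=Q(f),\qquad x\in\mathbb T^3,\ v\in\mathbb R^3,\qquad |\mathbb T^3|=1. \tag{1}$$
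Let $d\sigma$ be the uniform probability measure on $\mathbb S^2$, and put
$$z=v-v_*,\qquad v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad d\nu=dv\,dv_*\,d\sigma .$$
As usual $f_*,f',f_*'$ are the values of $f$ at $v_*,v',v_*'$. The Boltzmann–Nordheim operator is
$$Q_B(f)=\iint B\,\big[f'f_*'(1+f+f_*)-ff_*(1+f'+f_*')\big]\,dv_*\,d\sigma ,$$
where $B\ge0$ is a function of $|z|$ and $|z\cdot\sigma|$. The Landau–Bose–Einstein operator is
$$Q_L(f)=\nabla_v\cdot\int\Psi(|z|)\,a(z)\big[F_*\nabla f-F(\nabla f)_*\big]dv_*,\qquad F=f(1+f),\quad a(z)=|z|^2I-z\otimes z .$$

For a function $f\geq0$ of $v$ alone, its mass, energy and entropy are
$$M(f)=\int f,\qquad E(f)=\int|v|^2f,\qquad S(f)=\int\big[(1+f)\log(1+f)-f\log f\big].$$
For initial data $f_0$ put $\mathcal M=\int M(f_0)\,dx$ and $\mathcal E=\int E(f_0)\,dx$, in the frame where the total momentum vanishes. The data are **supercritical** if
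$$\mathcal M>\kappa\,\mathcal E^{3/5},\qquad \kappa=\Big(\frac{2\pi}3\Big)^{3/5}\frac{\zeta(3/2)}{\zeta(5/2)^{3/5}} .$$
Equivalently, the temperature is below the Bose–Einstein critical temperature, and the equilibrium contains a Dirac mass. The problem is whether supercritical solutions must become singular in finite time.

### 1.2 Previous results

*Homogeneous radial solutions.* For hard spheres ($B=|z|$), Escobedo and Velázquez [8, 9] proved finite-time blow-up and condensation for supercritical data; see also Lu [19]. Cai and Lu [4, 5] and, most recently, Luo and Liu [20] extended condensation to kernels that behave like $|z|^{1+2\eta}$ near $z=0$, with $0\le\eta<1$. For $\eta\ge1$ no condensate is created [5]. These proofs depend on the reduction to a single energy variable.

*Without symmetry.* Briant and Einav [3] proved local well-posedness of the homogeneous equation for Maxwellian and hard cutoff kernels. Global solutions are known at high temperature (Li and Lu [15]) and near regular equilibria (for example Ouyang and Wu [21]). At low temperature, Lu's concentration theorem [18] implies that no homogeneous solution is bounded uniformly on $[0,\infty)\times\mathbb R^3$; see the discussions in [3, 15]. This gives neither a finite blow-up time nor a growth rate. Staffilani and Tran [23] obtained condensation, in finite or infinite time, for special non-radial solutions of a different model with collinear three-wave interactions.

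*The Landau–Bose–Einstein equation.* Condensation is predicted by Levkov, Panin and Tkachev [14] and by Chavanis [6]. Smooth solutions near equilibrium are due to Gualdani, Pavlović and Wynter; see the account in [11]. In contrast, the classical homogeneous Landau equation does not blow up [12], and its fermionic version has global smooth solutions [10]. Toscani [25] proved blow-up for the simpler Kaniadakis–Quarati equation.

I know of no previous finite-time blow-up theorem for non-radial or inhomogeneous solutions of the Boltzmann–Nordheim equation, for any kernel. I know of none at all for the Landau–Bose–Einstein equation.

### 1.3 New results

For $\alpha\ge0$, say that $B$ satisfies $(H_\alpha)$ if for every $R$ there is $b_R>0$ such that
$$B\ge b_R|z|^\alpha\quad\text{for }0<|z|\le R .$$
Call the operator **soft** if it is $Q_B$ with $(H_0)$, or $Q_L$ with $\Psi\ge b_R>0$ on $(0,R]$ for every $R$. No upper bound or angular cutoff is assumed. Examples are:

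- Maxwellian and soft kernels $B=|z|^\gamma b$ with $\gamma\le0$ and angular factor $b$ bounded below;
- the unitary Bose gas, $B=|z|^{-1}$;
- the Born kernels $|z|\,(|v-v'|^{p-3}+|v-v_*'|^{p-3})^2$ of the potentials $|x|^{-p}$, $1<p\le5/2$;
- the Landau–Coulomb kernel $\Psi=|z|^{-3}$.

With $\Gamma(p,q)=(p-q)\log(p/q)\in[0,\infty]$ and $\Gamma(0,0)=0$, the entropy productions are
$$D_B(f)=\frac14\int B\,\Gamma\big(f'f_*'(1+f)(1+f_*),\ ff_*(1+f')(1+f_*')\big)\,d\nu,$$
$$D_L(f)=\frac12\iint\Psi\,\big|z\times\big(\sqrt{F_*}\,Y-\sqrt F\,Y_*\big)\big|^2dv\,dv_*,\qquad Y=\frac{\nabla f}{\sqrt F}:=\frac{2\nabla\sqrt f}{\sqrt{1+f}} .$$
We set $D_L(f)=\infty$ unless $\sqrt f\in H^1_{\rm loc}$. We write $D$ for either functional.

**Theorem 1.** *Let the operator be soft. For every $\varepsilon>0$ there is $C_\varepsilon$ such that every $f\ge0$ on $\mathbb R^3$ with finite mass and energy satisfies*
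$$M(f)\le\kappa E(f)^{3/5}+\varepsilon\big(1+E(f)\big)+C_\varepsilon D(f). \tag{2}$$
*If $B$ satisfies $(H_\alpha)$ with $\alpha>0$, then (2) holds for bounded $f$ with $D(f)$ replaced by $(1+\|f\|_\infty)^{\alpha/3}D(f)$.*

An **entropy solution** on $(0,T)$ is a nonnegative function solving (1), in any sense, such that for almost every $t$
$$\int M(f(t))\,dx=\mathcal M,\qquad \int E(f(t))\,dx\le\mathcal E,\qquad \int_0^t\!\!\int D(f)\,dx\,ds\le\int\big[S(f(t))-S(f_0)\big]dx. \tag{3}$$
Only (3) will be used. It holds, with equalities, for classical solutions that decay enough to justify the conservation laws and the H-theorem.

**Theorem 2.** *Let $\mathcal M>\kappa\mathcal E^{3/5}$. In each case below there is $T_*<\infty$, depending only on $\mathcal M$, $\mathcal E$ and the kernel, such that every entropy solution on $(0,T)$ satisfies the stated bound.*

*(a) If the operator is soft, then $T\le T_*$.*

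*(b) If $B$ satisfies $(H_\alpha)$ with $\alpha>0$, then*
$$\int_0^T\big(1+\|f(t)\|_{L^\infty_{x,v}}\big)^{-\alpha/3}dt\le T_* .$$
*In particular, a global hard-sphere solution has $t^{-3}\|f\|_{L^\infty((0,t)\times\mathbb T^3\times\mathbb R^3)}\to\infty$.*

The constant $\kappa$ is sharp: whenever $0<\mathcal M<\kappa\mathcal E^{3/5}$, there is a smooth stationary Bose–Einstein distribution with that mass and energy.

For cutoff kernels we also construct the solution and identify what blows up. Write $\langle v\rangle=(1+|v|^2)^{1/2}$.

**Theorem 3.** *Let $B$ satisfy $(H_0)$ and $B\le C(1+|z|^{-p})$ for some $0\le p<3$. Let $0\le f_0\le C\langle v\rangle^{-k}$, $k>5$, be supercritical. Then (1) has a unique maximal mild solution with $\langle v\rangle^kf$ bounded locally in time. Its lifespan satisfies $T_{\max}\le T_*$, and*
$$\limsup_{t\uparrow T_{\max}}\Big(\|f(t)\|_{L^\infty_{x,v}}+\Big\|\int\langle v\rangle^2f(t)\,dv\Big\|_{L^\infty_x}\Big)=\infty .$$
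*If $f_0$ does not depend on $x$, then $\limsup_{t\uparrow T_{\max}}\|f(t)\|_\infty=\infty$.*

**What is not proved.** Finite-time blow-up for non-radial hard spheres remains open. The time $T_*$ is not explicit, because one step uses compactness. For the Landau and non-cutoff operators I do not construct local solutions; Theorem 2 bounds the lifespan of any solution satisfying (3). I do not describe the singularity or continue the solution past it.

### 1.4 Method and credits

The strategy comes from Staffilani and Tran's proof of a finite-time energy cascade for radial wave kinetic equations [24], which has an antecedent in [9]. One decomposes into scales and proves a dichotomy at each scale. Either the conserved quantity is also present at the next scale, or a bounded monotone functional is produced at a definite rate. Summing over the scales bounds the lifetime.

The monotone functionals in [24] come from convex test functions of the frequency, and require radial symmetry. Here the functional is the entropy, and the scales are the *level sets of $f$*, which need no centre or symmetry. The dichotomy is Lemma 5. In a collision that produces little entropy, $1/f$ is nearly additive where $f$ is large. Such collisions dilate a level set by $\sqrt2$ while only halving the level. Since $(\sqrt2)^3>2$, lower levels must then carry more mass than higher ones.

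Several ingredients are borrowed:

- The $\sqrt2$ geometry is that of the Carleman and Pulvirenti–Wennberg lower bounds [22].
- The substitution $f/(1+f)$ is standard; see [1, 8, 17].
- Section 5 begins with a computation of Desvillettes–Villani type [7].
- Section 6 uses a simple case of the regularity of the gain operator [2, 16], which we reprove.

## 2. Preliminaries

In Sections 2–6, $f:\mathbb R^3\to[0,\infty)$ is a Borel function with finite $M=M(f)$ and $E=E(f)$. We write $\mathbb B_R=\{|v|\le R\}$. Let $\widetilde D=D$ in the soft case, and $\widetilde D=(1+\|f\|_\infty)^{\alpha/3}D$ under $(H_\alpha)$ with $\alpha>0$. Put
$$g=\frac f{1+f},\qquad u=-\log g\in(0,\infty],\qquad s=u+u_*,\qquad s'=u'+u_*',$$
and $G=e^{-s/2}=\sqrt{gg_*}$, $G'=e^{-s'/2}$. We have
$$f\le 1/u\le1+f,\qquad\text{and}\qquad 1+f\le 3f\ \text{ where }u\le1. \tag{4}$$

The function $\Gamma$ is homogeneous of degree one, and $\Gamma(p,q)\ge4(\sqrt p-\sqrt q)^2$. Hence
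$$D_B\ge\int B\,(1+f)(1+f_*)(1+f')(1+f_*')\,(G-G')^2\,d\nu. \tag{5}$$

For the Landau operator, $\nabla\sqrt g=Y/(2(1+f))$. In the variables $\big(\frac{v+v_*}2,z\big)$ this gives
$$\nabla_zG=\frac{\sqrt{F_*}\,Y-\sqrt F\,Y_*}{4(1+f)(1+f_*)} .$$
The Poincaré inequality on each sphere $|z|=\text{const}$ then yields
$$D_L\ge8\iint\Psi\,|z\times\nabla_zG|^2\,dv\,dv_*\ge8\int\Psi\,(G-G')^2\,d\nu. \tag{6}$$

The main work is the following estimate, proved in Sections 3–5.

**Proposition 4 (no concentration).** *For every $\eta>0$ there are $\Lambda$ and $C$, depending only on $\eta$ and the kernel, such that*
$$\int_{\{f>\Lambda\}}f\le\eta\,(1+M+E)+C\widetilde D(f).$$

## 3. The dichotomy at one level

Given $L\ge2$ and $\lambda>0$, call a collision $(v,v_*,\sigma)$ **$\lambda$-bad** if
$$\min(s,s')\le L\lambda\qquad\text{and}\qquad\max(s,s')>\min(s,s')+\lambda .$$

**Lemma 5.** *There are absolute constants $L,K\ge2$ and $\delta>0$ with the following property. Let $A\subset\{u\le\lambda\}\cap\mathbb B_R$ have positive measure, and let $v\in A$. Then at least one of the following holds.*

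*(i) $|\{u\le L\lambda\}|\ge4L|A|$.*

*(ii) The set of $(v_*,\sigma)$ such that $(v,v_*,\sigma)$ is $\lambda$-bad and $K^{-1}|A|^{1/3}\le|v-v_*|\le KR$ has measure at least $\delta|A|$.*

*Proof.* An integer $N\ge2$, and then $\delta$, will be fixed at the end. Put $L=6\cdot2^N$ and $K=\max(16,2^{N/2})$. Translate so that $v=0$. Then $A\subset\mathbb B_{2R}$ and $u(0)\le\lambda$. In this proof $x,y,w$ denote velocities, and $\hat x=x/|x|$.

A collision of $0$ with $x$ produces a pair $(y,x-y)$. The law $\mu_x$ of $y$ is uniform on the sphere with diameter $[0,x]$, and is invariant under $y\mapsto x-y$. By Archimedes' theorem,
$$y=Ux+\sqrt{U(1-U)}\,|x|\,n, \tag{7}$$
where $U$ is uniform on $[0,1]$ and $n$ is an independent uniform unit vector orthogonal to $x$. Thus $|y|^2=U|x|^2$ and $|x-y|^2=(1-U)|x|^2$.

For $\varphi\ge0$,
$$\int dx\int_{|y|\ge|x|/8}\varphi(y)\,\mu_x(dy)=\int_{1/64}^1U^{-3/2}\,dU\int\varphi=14\int\varphi. \tag{8}$$
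Indeed, by rotation invariance it suffices to check this for radial $\varphi$, where it follows by scaling.

For $K^{-1}|A|^{1/3}\le|x|\le KR$, let $\beta(x)$ be the $\mu_x$-probability that the collision is $\lambda$-bad. Set $\beta(x)=0$ for other $x$. Assume that (ii) fails, so that $\int\beta<\delta|A|$. We prove (i).

**Step 1: from $A$ to a region of fixed shape.** The ball of radius $|A|^{1/3}/2$ has volume $\pi|A|/6$, so at least a third of $A$ lies outside it. By (8), the function
$$\beta_2(x)=\beta(x)+\int_{|y|\ge|x|/8}\beta(y)\,\mu_x(dy)$$
has integral less than $15\delta|A|$. So there is $x_0\in A$ with
$$\beta_2(x_0)\le45\delta,\qquad |A|^{1/3}/2\le r:=|x_0|\le2R .$$

Put $e=\hat x_0$ and $q=2^{1/(2N)}$. For $0\le k\le N$ define
$$\Omega_k=\Big\{x:\ \frac{q^k}{64}<\frac{|x|^2}{2^kr^2}<\frac{q^{-k}}{16},\quad \hat x\cdot e>-\frac12\Big\},$$
$$t_k=6\cdot2^k-1,\qquad Z_k=\Omega_k\cap\{u>t_k\lambda\}.$$
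Every $\Omega_k$, and the shell $r/8\le|x|\le r$, lies in the range $K^{-1}|A|^{1/3}\le|x|\le KR$.

Draw $y$ from $\mu_{x_0}$, and then $w$ from $\mu_y$. If neither collision is bad, then $u(y)\le u(0)+u(x_0)+\lambda\le3\lambda$, and likewise $u(w)\le5\lambda=t_0\lambda$. Also, $w\in\Omega_0$ forces $|y|\ge|w|>r/8$. Hence
$$\mathbb P(w\in Z_0)\le\beta_2(x_0)\le45\delta .$$

We now bound the law of $w$ from below. Given $y$, we have $w=(y\cdot\omega)\omega$, where $\omega$ has density $(y\cdot\omega)_+/(\pi|y|)$ with respect to surface measure on $\mathbb S^2$. For fixed $\omega$, the variable $y\cdot\omega$ is uniform on
$$\big[\tfrac r2(e\cdot\omega-1),\ \tfrac r2(e\cdot\omega+1)\big].$$
This interval has length $r$, and contains $[0,r/4]$ when $e\cdot\omega>-1/2$. Since $|y|\le r$,
$$\mathbb P(w\in Z_0)\ge\frac1{\pi r^2}\int_{e\cdot\omega>-1/2}\int_0^{r/4}\mathbf 1_{Z_0}(t\omega)\,t\,dt\,d\omega\ge\frac{4|Z_0|}{\pi r^3}.$$
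Therefore $|Z_0|\le45\delta r^3$.

**Step 2: growth.** Let $x\in\Omega_{k+1}$, where $k<N$. In (7) consider the event
$$|2U-1|\le1-1/q,\qquad|n\cdot e|\le1/8 .$$
Its probability is at least $p_N=(1-1/q)/(4\pi)$.

On this event both $y$ and $x-y$ belong to $\Omega_k$. The radial condition holds because $2U$ and $2(1-U)$ lie in $[1/q,q]$. For the angular condition, $U$ and $1-U$ are at most $0.6$, so
$$\hat y\cdot e=\sqrt U\,\hat x\cdot e+\sqrt{1-U}\,n\cdot e\ge-\sqrt{0.6}\,\big(\tfrac12+\tfrac18\big)>-\tfrac12 .$$
The same bound holds for $x-y$.

Suppose also that $x\in Z_{k+1}$ and that neither $y$ nor $x-y$ is in $Z_k$. Then
$$s'\le2t_k\lambda\le L\lambda,\qquad s\ge u(x)>t_{k+1}\lambda=(2t_k+1)\lambda ,$$
so the collision is bad. Thus every $x\in Z_{k+1}$ satisfies
$$p_N\le\beta(x)+2\int_{|y|\ge|x|/8}\mathbf 1_{Z_k}(y)\,\mu_x(dy).$$
Integrating, and using (8) and $|A|\le8r^3$, gives
$$p_N|Z_{k+1}|\le8\delta r^3+28|Z_k| .$$
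By induction, $|Z_N|\le C_N\delta r^3$ with $C_N$ depending only on $N$.

**Step 3: choice of constants.** Since $q^N=\sqrt2$, we have $|\Omega_N|=c_02^{3N/2}r^3$ with $c_0>0$ independent of $N$. Choose $N$ so that $c_02^{3N/2}\ge64L=384\cdot2^N$. Then choose $\delta$ so that $C_N\delta\le32L$. We obtain
$$|\{u\le L\lambda\}|\ge|\Omega_N|-|Z_N|\ge32Lr^3\ge4L|A|.\qquad\blacksquare$$

## 4. Proposition 4 for the Boltzmann–Nordheim operator

Fix $L,K,\delta$ from Lemma 5.

**Lemma 6.** *There is an absolute $c>0$ such that, if $L\lambda\le1$, every $\lambda$-bad collision satisfies*
$$(1+f_*)(1+f')(1+f_*')(G-G')^2\ge c/\lambda .$$

*Proof.* Let $s_-=\min(s,s')$, $s_+=\max(s,s')$ and $\tau=\min(s_+,1)$. Note that $\tau\ge\lambda$. We have $s_-\le1$ and $s_+-s_->\lambda\ge s_-/L$, so $s_+-s_-\ge s_+/(L+1)$. It follows that $|G-G'|\ge c\tau$.

By (4), each particle of the pair with sum $s_-$ has $1+f\ge1/(L\lambda)$. Each particle of the other pair has $1+f\ge1/\tau$. So the product of any three of the four factors is at least
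$$\min\big\{(L\lambda)^{-2}\tau^{-1},\ (L\lambda)^{-1}\tau^{-2}\big\}.$$
Multiply by $c^2\tau^2$ and use $\tau\ge\lambda$. ∎

Since $u>0$, a given collision is $L^{-j}$-bad for only finitely many $j\ge1$. The sum of $L^j$ over these $j$ is at most twice its largest term. Thus (5) and Lemma 6 give
$$D\ge c\sum_{j\ge1}L^j\int B\,(1+f)\,\mathbf 1_{\{L^{-j}\text{-bad}\}}\,d\nu. \tag{9}$$

Fix $R>0$. For $j\ge0$ put
$$m_j=L^j\,|\{u\le L^{-j}\}|,\qquad A_j=\{u\le L^{-j}\}\cap\mathbb B_R,\qquad n_j=L^j|A_j| .$$
Summing geometric series pointwise and using (4), we find
$$m_0\le3M,\qquad\sum_{j\ge0}(m_j-n_j)\le\frac{6E}{R^2},\qquad\sum_{i\ge j}n_i\le2\int_{A_j}(1+f),\qquad\int_{\{f>L^J\}}f\le L\sum_{j\ge J}m_j. \tag{10}$$

Let $\mathcal D$ be the set of $j\ge1$ with $m_j>m_{j-1}/2$ and $n_j>m_j/2$. By this definition, every $j\ge1$ satisfies
$$m_j\le\tfrac12m_{j-1}+2(m_j-n_j)+2n_j\mathbf 1_{\mathcal D}(j).$$
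Iterate this inequality, sum over $j\ge J$, and use (10). With an absolute constant $C$,
$$\int_{\{f>L^J\}}f\le C\Big(2^{-J}M+\frac E{R^2}+\sum_{j\in\mathcal D}n_j\Big). \tag{11}$$

It remains to bound the last sum. For $j\in\mathcal D$ we have $m_{j-1}<4n_j$, that is,
$$|\{u\le L\cdot L^{-j}\}|<4L|A_j| .$$
So alternative (ii) of Lemma 5 holds with $\lambda=L^{-j}$ and $A=A_j$, for *every* $v\in A_j$. By (9), (10) and $(H_\alpha)$,
$$D\ge c\,b_{KR}K^{-\alpha}\sum_{j\in\mathcal D}|A_j|^{\alpha/3}\,n_j\sum_{i\ge j}n_i. \tag{12}$$

If $\alpha=0$, the double sum is at least $\frac12\big(\sum_{\mathcal D}n_j\big)^2$. Hence $\sum_{\mathcal D}n_j\le C_RD^{1/2}$.

If $\alpha>0$, a single term of (12) gives $n_j^{2+\alpha/3}\le C_RL^{j\alpha/3}D$ for $j\in\mathcal D$. For such $j$ we have $|A_j|>0$, so $L^j\le1+\|f\|_\infty$ by (4). Summing a geometric series gives
$$\sum_{j\in\mathcal D}n_j\le C_R\widetilde D^{\,3/(6+\alpha)} .$$

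In both cases, choose $J$ and $R$ large in (11) and apply Young's inequality. This proves Proposition 4 for $Q_B$. ∎

## 5. Proposition 4 for the Landau–Bose–Einstein operator

In this section $C$ denotes absolute constants. Assume $D<\infty$, and fix $R>0$ and an integer $n\ge1$. We prove
$$\int_{\{f>2^n\}}f\le\frac C{\sqrt n}\Big(M+\sqrt{D/b_{4R}}\Big)+\frac{C2^nE}{R^2}. \tag{13}$$
The proposition follows by choosing $n$ large, then $R$ large, and applying Young's inequality.

Take a smooth radial $0\le\chi\le1$, equal to $1$ on $\mathbb B_R$, supported in $\mathbb B_{2R}$, with $|\nabla\chi|\le2/R$. Put $h=\chi^2F$ and $W=\chi Y$. Since $\sqrt f\in H^1_{\rm loc}$, we have $h\in L^1$, $W\in L^2$ and $f\in W^{1,1}_{\rm loc}$. We may assume $\int h>0$, since otherwise (13) is immediate.

**Step 1: a product bound.** Insert $\chi^2\chi_*^2$ in the definition of $D$ and expand the square:
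$$\frac D{b_{4R}}\ge\iint h_*\,W^{T}a(z)W-\iint\chi^2\chi_*^2\,(\nabla f)^Ta(z)(\nabla f)_* .$$
Integrate the last term by parts in $v$ and in $v_*$. The functions $\partial_{v_i}\partial_{v_{*k}}(\chi^2\chi_*^2a_{ik})$ are bounded independently of $R$. So that term is at most $CM^2$ in absolute value.

Let $\bar v$ be the barycentre of $h$. Rotate the coordinates so that
$$\int h\,(v-\bar v)\otimes(v-\bar v)\,dv=\operatorname{diag}(P_1,P_2,P_3).$$
Then
$$\int h_*\,a(v-v_*)\,dv_*=\Big(\int h\Big)a(v-\bar v)+\operatorname{diag}(P_2+P_3,\ P_1+P_3,\ P_1+P_2),$$
and $a(v-\bar v)\ge0$. With $J_i=\int W_i^2$ we get $\sum_{i\ne k}J_iP_k\le D/b_{4R}+CM^2$. Put $P=(P_1P_2P_3)^{1/3}$ and $J=(J_1J_2J_3)^{1/3}$. By the arithmetic–geometric mean inequality,
$$PJ\le D/b_{4R}+CM^2. \tag{14}$$

**Step 2: levels.** Let
$$\Sigma_j=\{f>2^j\}\cap\mathbb B_R,\qquad V_j=|\Sigma_j|,\qquad O_j=|\{f>2^j\}\setminus\mathbb B_R| .$$
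Call $j\ge n$ *interior* if $V_j\ge256\,O_{j-n}$. The other levels $j\geq n$ satisfy
$$\sum_{j\text{ not interior}}2^jV_j\le256\cdot2^n\sum_{i\ge0}2^iO_i\le\frac{C2^nE}{R^2}. \tag{15}$$

For interior $j$ put $\psi_j=\min\{1,(\log_2f-j+n)_+/n\}$. The one-dimensional Poincaré inequality on an interval of length $4R$ gives
$$\|\psi_j\partial_i\chi\|_2\le\frac{2O_{j-n}^{1/2}}R\le\frac{V_j^{1/2}}{8R}\le\frac{\|\chi\psi_j\|_2}{8R}\le\frac12\|\partial_i(\chi\psi_j)\|_2 .$$
Hence $\|\partial_i(\chi\psi_j)\|_2\le2\|\chi\partial_i\psi_j\|_2$.

The Sobolev inequality, after rescaling each coordinate, reads $\|\phi\|_6^2\le C\prod_i\|\partial_i\phi\|_2^{2/3}$. Applied to $\phi=\chi\psi_j$, it gives
$$V_j^{1/3}\le C\prod_{i=1}^3\|\chi\partial_i\psi_j\|_2^{2/3}.$$
At almost every point, at most $n$ of the gradients $\nabla\psi_j$ are nonzero, and all of them vanish where $f\le1$. Therefore $\sum_j|\partial_i\psi_j|^2\le CY_i^2/n$. By Hölder's inequality,
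$$\sum_{j\text{ interior}}V_j^{1/3}\le CJ/n. \tag{16}$$

**Step 3: moments.** Put $P_{ij}=\int_{\Sigma_j}(v_i-\bar v_i)^2dv$. If $V_j>0$, Chebyshev's inequality shows that at least half of $\Sigma_j$ lies in the box
$$\{(v_i-\bar v_i)^2\le6P_{ij}/V_j,\ i=1,2,3\}.$$
Comparing volumes gives $V_j^{5/3}\le C\prod_iP_{ij}^{1/3}$. Moreover $\sum_j4^jP_{ij}\le\frac43P_i$, because $h\ge f^2$ on $\mathbb B_R$. By Hölder's inequality,
$$\sum_j4^jV_j^{5/3}\le CP. \tag{17}$$

By (16), (17) and Cauchy–Schwarz, $\sum_{j\text{ interior}}2^jV_j\le C(PJ/n)^{1/2}$. Finally,
$$\int_{\{f>2^n\}}f\le\frac E{R^2}+2\sum_{j\ge n}2^jV_j .$$
Together with (14) and (15), this proves (13). ∎

## 6. Proof of Theorem 1

Suppose the theorem fails for some $\varepsilon>0$. Then there are functions $f_n$, with masses $M_n$, energies $E_n$ and $\widetilde D_n=\widetilde D(f_n)$, such that
$$M_n>\kappa E_n^{3/5}+\varepsilon(1+E_n)+n\widetilde D_n. \tag{18}$$

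**Step 1: bounds.** By (18), $1+E_n\le M_n/\varepsilon$ and $\widetilde D_n\le M_n/n$. Proposition 4 gives
$$M_n\le\Lambda|\mathbb B_R|+M_n\Big(\frac1{\varepsilon R^2}+\eta\Big(1+\frac1\varepsilon\Big)+\frac Cn\Big).$$
Taking $\eta$ small and $R$ large shows that $M_n$ is bounded. Hence $E_n$ is bounded and $D(f_n)\le\widetilde D_n\to0$. Applying Proposition 4 again, with arbitrary $\eta$, gives
$$\lim_{\Lambda\to\infty}\limsup_{n\to\infty}\int_{\{f_n>\Lambda\}}f_n=0. \tag{19}$$

Let $g_n=f_n/(1+f_n)\le\min(1,f_n)$. Since $M_n\ge\varepsilon$ and $\int g_n\ge(1+\Lambda)^{-1}\int_{\{f_n\le\Lambda\}}f_n$, we have $\liminf\int g_n>0$.

**Step 2: asymptotic detailed balance.** By (5) or (6), the integral of $(G_n-G_n')^2$ over $\{1/R\le|z|\le R\}$ tends to zero for each $R$. Collisions preserve $|z|$ and $\nu$. So the integral over the complementary region is at most
$$4\iint_{|z|\notin[1/R,R]}g_ng_{n*}\le C\big(M_nR^{-3}+M_nE_nR^{-2}\big).$$
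Thus $G_n-G_n'\to0$ in $L^2(\nu)$. Since $\|G_n\|_{L^2(\nu)}=\|G_n'\|_{L^2(\nu)}\le M_n$,
$$\int|g_ng_{n*}-g_n'g_{n*}'|\,d\nu\to0. \tag{20}$$

**Step 3: compactness.** Let $q_n(v)=\iint g_n'g_{n*}'\,dv_*\,d\sigma$. By (20), $q_n-g_n\int g_n\to0$ in $L^1$. Bobylev's identity (see [26]) states that
$$\widehat{q_n}(\xi)=\int\widehat{g_n}\Big(\frac{\xi+|\xi|\sigma}2\Big)\,\widehat{g_n}\Big(\frac{\xi-|\xi|\sigma}2\Big)\,d\sigma .$$
So $|\widehat{q_n}(\xi)|$ is at most the mean of $|\widehat{g_n}|^2$ over a sphere of area $\pi|\xi|^2$.

For $\phi\in H^1(\mathbb R^3)$, the integral of $|\phi|^2$ over any sphere is at most $2\|\phi\|_2\|\nabla\phi\|_2$. This follows by integrating along outward rays. Since $\|g_n\|_2^2\le M_n$ and $\||v|g_n\|_2^2\le E_n$, we obtain
$$|\widehat{q_n}(\xi)|\le\min\big\{M_n^2,\ C\sqrt{M_nE_n}\,|\xi|^{-2}\big\}.$$
Hence $(q_n)$ is bounded in $H^{1/4}$, and so is precompact in $L^1_{\rm loc}$. The same is then true of $(g_n)$. By the energy bound, a subsequence of $(g_n)$ converges in $L^1$ and almost everywhere to some $g\ne0$. This limit has finite energy and satisfies $0\le g\le1$.

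**Step 4: the limit.** By (20), $gg_*=g'g_*'$ almost everywhere. A nonzero, nonnegative solution of this equation with finite mass and energy is a Maxwellian (the classical equality case of the H-theorem; see [26]). So
$$g=\theta e^{-\beta|v-v_0|^2},\qquad \beta>0,\quad 0<\theta\le1 .$$

Along the subsequence, $f_n\to f_\infty:=g/(1-g)$ almost everywhere. By (19) and the energy bound, $M_n\to M(f_\infty)$. By Fatou's lemma, $E(f_\infty)\le\liminf E_n$. So (18) gives
$$M(f_\infty)\ge\kappa E(f_\infty)^{3/5}+\varepsilon. \tag{21}$$

On the other hand, put $\ell_p(\theta)=\sum_{k\ge1}\theta^kk^{-p}$. Expanding $f_\infty=\sum_{k\ge1}g^k$ gives
$$M(f_\infty)=\Big(\frac\pi\beta\Big)^{3/2}\ell_{3/2}(\theta),\qquad E(f_\infty)\ge\frac3{2\beta}\Big(\frac\pi\beta\Big)^{3/2}\ell_{5/2}(\theta).$$
The ratio $\ell_{3/2}/\ell_{5/2}^{3/5}$ increases with $\theta$, because $\theta\ell_p'=\ell_{p-1}$ and $\ell_{3/2}^2\le\ell_{1/2}\ell_{5/2}$. Comparing with $\theta=1$ gives $M(f_\infty)\le\kappa E(f_\infty)^{3/5}$. This contradicts (21). ∎

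## 7. Proof of Theorem 2

Maximising over $f\geq 0$ gives the pointwise bound
$$0\le(1+f)\log(1+f)-f\log f\le|v|^2f-\log\big(1-e^{-|v|^2}\big). \tag{22}$$
Hence (3) implies
$$\int_0^T\!\!\int D(f)\,dx\,dt\le\mathcal E+\pi^{3/2}\zeta(5/2).$$

Let $\Delta=\mathcal M-\kappa\mathcal E^{3/5}>0$ and $\varepsilon=\Delta/(2+2\mathcal E)$. Apply (2) to $f(t,x,\cdot)$ and integrate in $x$. By Jensen's inequality, $\int E(f)^{3/5}dx\le\mathcal E^{3/5}$. In the soft case we obtain, for almost every $t$,
$$\frac\Delta2\le C_\varepsilon\int D(f(t))\,dx .$$
This proves (a), with
$$T_*=\frac{2C_\varepsilon}\Delta\big(\mathcal E+\pi^{3/2}\zeta(5/2)\big).$$

Under $(H_\alpha)$ the same argument gives
$$\frac\Delta2\big(1+\|f(t)\|_\infty\big)^{-\alpha/3}\le C_\varepsilon\int D(f(t))\,dx ,$$
where the left side is zero if $f(t)$ is unbounded. This proves the integral bound in (b). The last assertion follows because a nonincreasing integrable function on $(0,\infty)$ is $o(1/t)$. ∎

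## 8. Proof of Theorem 3

Increasing $p$ if necessary, assume $1<p<3$. Put
$$\|h\|=\|\langle v\rangle^kh\|_\infty,\qquad\mathcal N(h)=\|h\|_\infty+\Big\|\int\langle v\rangle^2|h|\,dv\Big\|_{L^\infty_x}.$$
Since $k>5$, we have $\mathcal N(h)\le C\|h\|$.

**The collision estimate.** Write $v_*'=v+y$ and $v'=v+w$. Then $y\perp w$ and $|z|^2=|y|^2+|w|^2$. Carleman's change of variables (see [26]) is
$$dv_*\,d\sigma=\frac{dy\,dw}{\pi|y||z|},$$
where $dw$ is area measure on the plane $y^\perp$.

Where $|v'|\ge|v_*'|$ we have $|v|\le\sqrt2|v'|$, and hence $\langle v'\rangle\ge c(\langle v\rangle+|w|)$. Therefore
$$\begin{aligned}\langle v\rangle^k\iint_{|v'|\ge|v_*'|}B\,|f'h_*'|\,dv_*d\sigma&\le C\|f\|\int\frac{|h(v+y)|}{|y|}\int_{y^\perp}\Big(1+\frac{|w|}{\langle v\rangle}\Big)^{-k}\big(|z|^{-1}+|z|^{-1-p}\big)\,dw\,dy\\&\le C\|f\|\int|h(v+y)|\Big(\frac{\langle v\rangle}{|y|}+|y|^{-p}\Big)dy\\&\le C\|f\|\,\mathcal N(h).\end{aligned}$$
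In the last step, the term $|y|^{-p}$ is controlled by the $L^1$ and $L^\infty$ norms of $h$. The term $\langle v\rangle/|y|$ is treated in three regions:

- for $|y|\le\langle v\rangle^{-1/2}$, use $\|h\|_\infty$;
- for $|y|\ge\langle v\rangle/2$, use $\int|h|$;
- elsewhere, $\langle v\rangle/|y|\le\langle v\rangle^{3/2}\le C\langle v+y\rangle^2$.

The region $|v'|\le|v_*'|$ is symmetric, with $f$ and $h$ exchanged. Also $\iint B|h_*|\,dv_*d\sigma\le C\mathcal N(h)$. Thus $Q_B$ is a sum of bounded bilinear and trilinear maps for the norm $\|\cdot\|$, and
$$\|Q_B(f)\|\le C\,(1+\|f\|_\infty)\,\mathcal N(f)\,\|f\|. \tag{23}$$

**Local solutions.** Free transport preserves $\|\cdot\|$. Picard iteration therefore gives a unique maximal mild solution, depending continuously on the data. The solution is nonnegative. Indeed, on a bounded set of nonnegative functions, $Q_B(f)+\Lambda f\ge0$ for large $\Lambda$, and one can iterate in the form
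$$(\partial_t+v\cdot\nabla_x+\Lambda)f=Q_B(f)+\Lambda f .$$
By (23) and Gronwall's lemma, if $T_{\max}<\infty$ then $\mathcal N(f(t))$ is unbounded as $t\uparrow T_{\max}$.

**Verification of (3).** Since $k>5$, all collision integrals converge absolutely against $\langle v\rangle^2$. The usual symmetrisation gives conservation of mass and energy.

Suppose first that $f_0\ge\eta e^{-|v|^2}$ for some $\eta>0$. On compact time intervals we then have $f\ge\eta e^{-\Lambda t-|v|^2}$, so $0\le\log(1+1/f)\le C\langle v\rangle^2$. The chain rule along characteristics and the same symmetrisation give the entropy identity.

For general $f_0$, apply this to $f_0+\eta e^{-|v|^2}$ and let $\eta\to0$. The solutions converge in $\|\cdot\|$ on compact subintervals of $[0,T_{\max})$. Their entropies converge by (22) and dominated convergence, and Fatou's lemma applies to $D_B$. This gives (3).

Theorem 2(a) now yields $T_{\max}\le T_*$, so $\mathcal N(f(t))$ is unbounded. In the homogeneous case $\int\langle v\rangle^2f\,dv$ is constant in time, so $\|f(t)\|_\infty$ is unbounded. ∎
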